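\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{fullpage}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}

\newcommand{\ip}[1]{\langle #1 \rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fa}{\mathfrak a}
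\newcommand{\fm}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Alekseevskii Conjecture for Almost Einstein Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the conclusion of the Strong Alekseevskii Conjecture for every $n$-manifold with cocompact isometry group whose Ricci curvatures lie within $10^{-6}n^{-2}$ of $-1$. The order $n^{-2}$ is optimal, even among simply-connected homogeneous spaces.
\end{abstract}

A homogeneous space of negative Ricci curvature need not be contractible \cite{DL,Will}. In 1975, Alekseevskii conjectured that the Einstein condition changes this: if $G/K$ is Einstein with negative scalar curvature, then $K$ is a maximal compact subgroup of $G$. Jablonski and Petersen \cite{JP} proposed a sharper form. Write a Levi subgroup of $G$ as the product $G_cG_{nc}$ of its compact and non-compact factors, and let $K_{nc}<G_{nc}$ be a connected subgroup with $\Ad(K_{nc})$ maximal compact in $\Ad(G_{nc})$.

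\begin{quote}
\textbf{Strong Alekseevskii Conjecture:} If $G/K$ is Einstein with negative scalar curvature, then a conjugate of $K$ contains both $G_c$ and $K_{nc}$.
\end{quote}

The main theorem of \cite{JP}, which builds on \cite{LL}, is the assertion about $G_c$. Both conjectures were later settled by B\"ohm and Lafuente \cite{BLeuc,BL}. Their method applies to cocompact actions that are not transitive. It is now known that a negative Einstein manifold with a connected, cocompact group of isometries is the Riemannian product of an Einstein solvmanifold and a compact manifold. This is due to B\"ohm and Lafuente \cite{BLuni} for unimodular groups and to Martinez Wagner \cite{MW} in general. In another direction, Chen, Chen and Zhu \cite{CCZ} have shown that a manifold with an immortal homogeneous Ricci flow is covered by $\R^n$.

\subsection*{Weakening the hypotheses.} Each of these results concerns exact solutions of an equation. We show that the conclusion of the conjecture already follows from a pinching condition, and we find the optimal order of pinching. The group is not assumed to be transitive or connected. Norms of tensors are Hilbert--Schmidt norms, and $1$ denotes the identity operator.

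\begin{thm}\label{thm:main}
Let $M$ be a complete, connected Riemannian $n$-manifold, let $I$ be a closed group of isometries with $I\backslash M$ compact, and let $G$ be the identity component of $I$. Assume that at every point
\begin{equation}\label{eq:pinch}
|\Ric+1|\le \eps\, n^{-3/2},\qquad \eps=10^{-6}.
\end{equation}
(This holds if all eigenvalues of $\Ric$ lie within $\eps n^{-2}$ of $-1$.) Let $K$ be any isotropy group of $G$. Then
\begin{enumerate}
\item[(i)] $K$ is a maximal compact subgroup of $G$,
\item[(ii)] a conjugate of $K$ contains both $G_c$ and $K_{nc}$, and
\item[(iii)] every $G$-orbit is a solvmanifold diffeomorphic to a Euclidean space, and $M$ is equivariantly diffeomorphic to $G/K\times B$, where $G$ acts trivially on $B$.
\end{enumerate}
\end{thm}

In particular, a homogeneous space satisfying \eqref{eq:pinch} is a solvmanifold diffeomorphic to $\R^n$. The theorem also applies to the universal cover of any closed manifold satisfying \eqref{eq:pinch}. No bound on the sectional curvature, the injectivity radius or the diameter of the quotient enters. Neither exponent can be improved, even for the original statement $G_c<K$ of \cite{JP}.

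\begin{thm}\label{thm:sharp}
There is a constant $C$ such that, for each $n\ge16$, some simply-connected $n$-dimensional Lie group with $G_c=SU(2)$ has a left-invariant metric with $|\Ric+1|\le Cn^{-3/2}$ and with all eigenvalues of $\Ric$ within $Cn^{-2}$ of $-1$.
\end{thm}

\begin{remark}
We do not determine the best value of $\eps$. The splitting in (iii) cannot be isometric in general, since small invariant perturbations of an Einstein product satisfy \eqref{eq:pinch}.
\end{remark}

The proof does not use the Alekseevskii Conjecture, but it takes its framework from \cite{BL}: one passes to cocompact subgroups and studies the $\beta$-volume and the scalar curvature of the orbits of the nilradical. As in \cite{JP}, we show that compact directions act (almost) skew-symmetrically on the nilradical and then apply the Bochner technique. Convexity on the space of inner products is used for a related purpose in \cite{MW}. The main new ingredients are a lower bound for the eigenvalues of a stratum label (Lemma \ref{lem:eigen}), a way of making a convex function monotone without losing its convexity (Proposition \ref{prop:test}), and a dimension-free treatment of $\mathfrak{sl}_2\R$.

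\section{The Bochner technique}

We identify the elements of a Lie algebra of isometries with Killing fields, and symmetric bilinear forms with operators. In this section $H$ is a closed, cocompact group of isometries of $M$, and ``invariant'' means $H$-invariant. For a function $\varrho$, we write $\Delta_\varrho=\Delta+\ip{\nabla\varrho,\nabla\,\cdot\,}$, and $\tau_\varrho\sigma=\tr\nabla d\sigma+d\sigma(\nabla\varrho)$ for maps $\sigma$.

\subsection{Averaging} The first lemma is a version of the modified Helmholtz decomposition of \cite{BL} which allows singular orbits.

\begin{lemma}\label{lem:av}
There are a probability measure on $H\backslash M$, whose integral we denote by $\av$, and a smooth function $u$ on $M$ with the following properties.
\begin{enumerate}
\item[(i)] $e^u$ is harmonic and $u(hx)=u(x)+\log|\det\Ad h|$. Invariant null sets of $M$ have measure zero.
\item[(ii)] If $f$ is smooth and invariant, then $\av\Delta f=\av\ip{\nabla u,\nabla f}=0$.
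\item[(iii)] If $f$ is $C^1$ and locally semiconvex, with invariant gradient, then $\av\Delta_uf\le0$, where $\Delta_uf$ is computed almost everywhere.
\item[(iv)] The tensor $\Theta=-\Hess u$ satisfies $\tr\Theta=|\nabla u|^2$ and $\av\ip{\Theta,\Theta+\Ric}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
No smooth invariant $f$ has $\Delta f>0$ everywhere. By the Hahn--Banach theorem, there is a probability measure with $\av\Delta f=0$ for all such $f$. For $\chi\in C_c^\infty(M)$ put $\bar\chi(x)=\int_H\chi(hx)\,dh$, using right Haar measure. The measure $\chi\mapsto\av\bar\chi$ on $M$ is positive and weakly harmonic, so it equals $e^u\,d\vol$ with $e^u$ harmonic. The transformation rule for $u$ is that of $dh$ under left translation.

Fix $\chi\ge0$ with $\bar\chi=1$. Then $\av f=\int\chi fe^u$ for invariant $f$, which completes (i). For a continuous invariant vector field $V$,
\begin{equation}\label{eq:div}
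\int\chi\dv(e^uV)=-\int(V\chi)e^u=-\av(V\bar\chi)=0.
\end{equation}
This gives (ii). It also gives (iii), because the distributional Laplacian of a semiconvex function is a measure with non-negative singular part.

Finally, $\Delta u=-|\nabla u|^2$ is invariant, so Bochner's formula and (ii) give $\av|\Theta|^2=-\av\Ric(\nabla u,\nabla u)$. Apply \eqref{eq:div} to $V=\Ric(\nabla u)$. By the Bianchi identity and (ii), we get $\av\Ric(\nabla u,\nabla u)=\av\ip{\Ric,\Theta}$.
\end{proof}

\subsection{Convex functions of the orbit metric} Let $\cP(\ff)$ be the symmetric space of inner products on a vector space $\ff$. Its geodesics through $q$ are $q(e^{t\xi}\cdot,e^{t\xi}\cdot)$ with $\xi$ self-adjoint, and they have speed $|\xi|$. The \emph{gradient} of a function $\Phi$ at $q$ is the $q$-self-adjoint operator $W$ with
$$\tfrac{d}{dt}\big|_{0}\Phi\big(q(e^{t\xi}\cdot,e^{t\xi}\cdot)\big)=\tr W\xi\qquad\text{for all }\xi\in\mathfrak{gl}(\ff).$$
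For example, $\log\vol q=\frac12\log\det q$ is affine and has gradient $1$. If $\ff$ is a unimodular Lie algebra, let $\Ric_q$ be the Ricci operator of the left-invariant metric $q$. In an orthonormal eigenbasis $U_i$ of $W$ with structure constants $\mu_{ijk}$,
\begin{equation}\label{eq:ric}
\ip{W,\Ric_q}=\tfrac14\sum\mu_{ijk}^2(W_k-W_i-W_j)-\tfrac12\sum W_i\tr(\ad U_i)^2.
\end{equation}

Now let $\fh$ be a Lie algebra of Killing fields on any Riemannian manifold, and let $\ff$ be a unimodular ideal whose non-zero elements vanish nowhere. Evaluation at $x$ defines $q_x\in\cP(\ff)$ and identifies $\ff$ with the vertical space. Define $F\ge0$ on $\ff$ by $F(U,U)=\sum\ip{\nabla_{e_i}U,e_j}^2$, where $e_i$ is a horizontal orthonormal basis.

Suppose that $\fh$ also acts by Killing fields on a Hadamard manifold $\cY$, and that $\sigma$ is a smooth equivariant map to $\cY$. Let $\Phi$ be convex and differentiable on $\cP(\ff)\times\cY$, with gradient $W$ in the first variable, and suppose that $Z\Phi$ is constant for each $Z\in\fh$. With $\theta_Z=\ad Z|_\ff$, set
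\begin{equation}\label{eq:Q}
Q(Z)=-d\Phi(\nabla_ZZ)=\tfrac12\ip{W,[\theta_Z,\theta_Z^t]}+Q'(Z),\qquad Q'(Z)=-\partial_\sigma\Phi(\nabla_ZZ).
\end{equation}
The formula follows from $e^{s\theta^t}e^{s\theta}=\exp\big(s(\theta+\theta^t)+\frac{s^2}2[\theta^t,\theta]+O(s^3)\big)$. Since $\Phi$ is convex, and affine along the flow of $Z$, we have $Q(Z)\ge0$.

\begin{lemma}\label{lem:key}
Let $f(x)=\Phi(q_x,\sigma(x))$, and let $\varrho$ be a smooth function annihilated by $\ff$. Then $f$ is $C^1$ and locally semiconvex. Wherever $f$ is twice differentiable,
$$\Delta_\varrho f\ \ge\ \ip{W,\Ric_q+F-\Ric+\Hess\varrho}+\sum_aQ'(U_a)+Q(Z)+\partial_\sigma\Phi(\tau_\varrho\sigma).$$
Here $U_a$ is a $q_x$-orthonormal basis of $\ff$, and $Z\in\fh$ is either zero or horizontal of unit length at $x$.
\end{lemma}

\begin{proof}
The regularity is that of a differentiable convex function composed with the smooth map $\phi=(q,\sigma)$. Convexity gives $\Hess f\ge d\Phi(\nabla d\phi)$. For $Z\in\fh$, equivariance gives $\Hess f(Z,Z)=-df(\nabla_ZZ)=d\Phi(\nabla d\phi(Z,Z))+Q(Z)$. Hence
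$$\Delta_\varrho f\ge\ip{W,\tau_\varrho q}+\sum_aQ(U_a)+Q(Z)+\partial_\sigma\Phi(\tau_\varrho\sigma).$$
We have $dq(\nabla\varrho)=\Hess\varrho|_\ff$. Bochner's formula for Killing fields gives
$$(\tr\nabla dq)_{aa}=|\nabla U_a|^2-\Ric(U_a,U_a)-\tfrac12\sum_c|\nabla\ip{U_a,U_c}|^2.$$
For horizontal $e$, the matrix $\ip{\nabla_eU_a,U_c}$ is symmetric. So the mixed components of $\nabla U_a$ cancel the horizontal derivatives in the last sum. The purely horizontal components give $F(U_a,U_a)$. By Koszul's formula, the purely vertical terms give
$$\sum_{b,c}\Big(\tfrac14(\mu_{bac}+\mu_{bca}+\mu_{acb})^2-\tfrac12(\mu_{bac}+\mu_{bca})^2\Big)=-\tfrac14\sum_{b,c}\mu_{bca}^2-\tfrac12\tr(\ad U_a)^2.$$
Choose the $U_a$ to diagonalize $W$. Adding $\sum_a(Q-Q')(U_a)=\frac12\sum\mu_{ajk}^2(W_k-W_j)$ and comparing with \eqref{eq:ric} proves the lemma.
\end{proof}

\begin{lemma}\label{lem:compact}
If $\Ric<0$, then $H$ has no non-trivial compact, connected, normal subgroup. Consequently, its connected nilradical $N$ has no non-trivial compact subgroup and acts freely.
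\end{lemma}

\begin{proof}
Passing to the connected center if it is non-trivial, we may assume that such a subgroup is a torus or is semi-simple. For a torus, $\det q$ is invariant and not identically zero. At its maximum, Lemma \ref{lem:key} gives $\Delta\log\vol q>0$, which is absurd. In the semi-simple case, apply Bochner's formula at a maximum of $\sum|U_a|^2$, where the $U_a$ are orthonormal for minus the Killing form. For the last claim, note that $N$ is closed and that its maximal compact subgroup is a characteristic torus.
\end{proof}

\section{The moment map}\label{sec:moment}

Let $\fn$ be a nilpotent Lie algebra of dimension $m$, with $1\le m\le n$ and bracket $\mu$. Then $\Ric_q$ is the moment map of the natural representation $\pi$ of $\mathfrak{gl}(\fn)$ on brackets: $\ip{\Ric_q,A}=\frac14\ip{\pi(A)\mu,\mu}$. We use the following consequences of the Kirwan--Ness stratification; see \cite{Lauret,BLimm,BLgit} and \cite[Appendix D]{BL}. The numbers $\beta_j$ are the eigenvalues of the operator called $\beta^+$ in \cite{BL,BLuni}. They all equal $1$ when $\fn$ is abelian.

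\begin{thm}[Lauret, B\"ohm--Lafuente]\label{thm:beta}
There is an $\Aut(\fn)$-invariant decreasing filtration $(\fn_{\ge s})_{s\in\R}$, with jumps $\beta_1\le\dots\le\beta_m$ counted with multiplicity, such that
\begin{enumerate}
\item[(i)] $[\fn_{\ge s},\fn_{\ge t}]\subset\fn_{\ge s+t}$ and $\sum\beta_j=\sum\beta_j^2$,
\item[(ii)] $\sum_s s\log|\det(\phi\text{ on }\fn_{\ge s}/\fn_{>s})|=\log|\det\phi|$ for every $\phi\in\Aut(\fn)$, and
\item[(iii)] on some $m$-dimensional metric nilpotent Lie algebra, $1+\Ric$ is a derivation with eigenvalues $\beta_1,\dots,\beta_m$.
\end{enumerate}
\end{thm}

The logarithmic $\beta$-volume is $b(q)=\sum_ss\log\vol(q\text{ on }\fn_{\ge s}/\fn_{>s})$. It is convex, because $\log\vol(q|_V)$ is convex for every subspace $V$. Its gradient $\beta=\beta_q$ acts as $s$ on the orthogonal complement of $\fn_{>s}$ in $\fn_{\ge s}$. By (i) and \eqref{eq:ric},
\begin{equation}\label{eq:beta}
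\ip{1+\Ric_q,\beta}\ge|\beta|^2.
\end{equation}

\subsection{The small eigenvalues} The next lemma combines Heber's estimate for derivations \cite{Heber} with the summation by parts behind Henrici's inequality \cite{Henrici}. What matters later is the factor $m^{-3}$ and the fact that the exponent of $j$ exceeds $1$.

\begin{lemma}\label{lem:eigen}
For all $j$, we have $\beta_j\ge j^{7/6}/(56m^3)$.
\end{lemma}

\begin{proof}
We may assume $\beta_j\le\frac12$. Work on the algebra of Theorem \ref{thm:beta}(iii), with $\beta=1+\Ric$. Let $e$ lie in the span of the first $j$ eigenvectors of $\beta$, and let $\theta=\ad e$. Since $\ip{\Ric e,e}\ge-\frac12|\theta|^2$, we have $|e|\le|\theta|$. So these $\theta$ form a space $\mathcal E$ of dimension $j$, on which $\ad\beta\le\beta_j$. As $\pi(\theta)\mu=0$,
$$|\pi(\theta^t)\mu|^2=4\ip{\Ric,[\theta,\theta^t]}=4\ip{[\beta,\theta],\theta}\le4\beta_j|\theta|^2 .$$
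Take any orthonormal family $\theta_a=\ad e_a$ in $\mathcal E$, with $1\le a\le r$. Put $C_{ab}=[\theta_a^t,\theta_b]$ and $N_{ab}=\ad(\theta_a^te_b)$. Then $(\pi(\theta_a^t)\mu)(e_b,\cdot)=C_{ab}-N_{ab}$. The map $\ad e\mapsto e$ is a contraction, so $|C-N|^2\le4r\beta_j$. The involution $A_{ab}\mapsto A_{ba}^t$ fixes $C$. It sends $N$ to an array orthogonal to $N$, because the Killing form vanishes. Thus $\ip{C,N}\le|C||N|/\sqrt2$, and $|C|^2\le2|C-N|^2$. Using $\ip{C_{aa},C_{bb}}=|C_{ab}|^2-|[\theta_a,\theta_b]|^2$, we obtain
\begin{equation}\label{eq:comm}
\Big|\sum_aC_{aa}\Big|^2\le\sum_{a,b}|C_{ab}|^2\le rD/m^3,\qquad\text{where }D=8m^3\beta_j .
\end{equation}

Choose an orthonormal basis in which all inner derivations are strictly lower triangular. Define quadratic forms on $\mathcal E$ by $P_s(\theta)=\sum_{k\le s<p}\theta_{pk}^2$. They vanish for $s=0$ and for $s\ge m$, and $(P_s-P_{s-1})(\theta_a,\theta_b)=(C_{ab})_{ss}$. The form
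$$P(\theta)=\sum_sP_s(\theta)=\sum(p-k)\theta_{pk}^2=-\sum_ss\,(P_s-P_{s-1})(\theta)$$
satisfies $P\ge1$. From Cauchy--Schwarz and \eqref{eq:comm}, with $r=1$ and $r=j$, we get
$$P\le\sqrt D,\qquad \tr P\le\sqrt{jD},\qquad\sum_s|P_s-P_{s-1}|\le\sqrt{jD}/m .$$
In particular, $D\ge j$.

Let $B=2\sqrt{D/j}$. Let $\Pi_s$ be the orthogonal projection of $\mathcal E\cong\mathcal E^*$ onto the span of the functionals $\theta\mapsto\theta_{pk}$ with $k\le s<p\le k+B$. Its rank is at most $B^2$. The squared norms of all the functionals $\theta_{pk}$ sum to $j$, and those with $p-k>B$ contribute at most $\tr P/B\le j/2$. Hence $\sum_s\ip{P_s,\Pi_s}\ge j/2$. Now compare $P_s$ with the mean of $P_{s+1},\dots,P_{s+L}$, which is at most $P/L$. This yields
$$j/2\le BL\sqrt{jD}/m+mB^2\sqrt D/L .$$
For $L=\lceil mj^{-1/4}\rceil$, the right side is at most $4Dj^{-1/4}+4D^{3/2}j^{-3/4}\le8D^{3/2}j^{-3/4}$. Therefore $D\ge j^{7/6}/7$.
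\end{proof}

\subsection{Constructing a test function} Fix a chain $\fn=\fn^0\supset\fn^1\supset\dots\supset0$ which refines the filtration and satisfies $[\fn,\fn^a]\subset\fn^{a+1}$. Put $\gr_a=\fn^a/\fn^{a+1}$, $\gr=\bigoplus\gr_a$, and $\cY=\prod\cP(\gr_a)$.

Call a function $\Phi$ on $\cP(\fn)\times\cY$ \emph{admissible} if it is convex and differentiable, is bounded below on each set $\{q':q'\ge q\}\times\{\sigma\}$, and changes by an additive constant under each automorphism preserving the chain. For example, $b$ is admissible. For a derivation $\theta$ preserving the chain, \eqref{eq:Q} defines $Q_\Phi(\theta)\ge0$. Let $S_q\theta$ be the $q$-symmetric part of $\theta$, and let $S_\sigma\theta$ be the $\sigma$-symmetric part of the map it induces on $\gr$. From now on, $\kappa=\eps n^{-3}$.

\begin{prop}\label{prop:test}
There is an admissible $\Phi$, with $\partial_\sigma\Phi$ bounded, whose gradient $W$ satisfies the following at every $(q,\sigma)$:
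\begin{enumerate}
\item[(i)] $W\ge0$,
\item[(ii)] $\ip{W,1+\Ric_q-\beta}\ge|W-\beta|^2-\kappa^2n^3$, and
\item[(iii)] $|S_q\theta|^2\le\frac{17}{16}|S_\sigma\theta|^2+\frac5\kappa Q_\Phi(\theta)$ for every derivation $\theta$ preserving the chain.
\end{enumerate}
\end{prop}

It is not hard to achieve (ii) and (iii). The work lies in adding (i), and for this we need two lemmas.

\begin{lemma}\label{lem:gap}
Let $\theta,\theta'$ be matrices with $\theta_{kj}=e^{t_k-t_j}\theta'_{kj}$, and let $S,S'$ be their symmetric parts. Let $\lambda\ge1$, and suppose that $w_k-w_j\ge\min\{1,\lambda(t_k-t_j)\}$ whenever $t_k>t_j$. Then $\mathcal G=\frac12\sum(w_k-w_j)(\theta_{kj}^2-\theta_{kj}'^2)$ is non-negative, and $|S|^2\le(1+\frac1\lambda)|S'|^2+2\mathcal G$.
\end{lemma}

\begin{proof}
Every term of $\mathcal G$ is non-negative. We treat separately the entries with $\lambda|t_k-t_j|\ge1$ and the remaining ones. For the former, $\theta_{kj}\theta_{jk}=\theta'_{kj}\theta'_{jk}$ gives $|S|^2-|S'|^2=\frac12\sum(\theta_{kj}^2-\theta_{kj}'^2)\le\mathcal G$. For the latter, $(\theta_{kj}-\theta'_{kj})^2\le\frac12|t_k-t_j|\,|\theta_{kj}^2-\theta_{kj}'^2|$, so $|S-S'|^2\le\mathcal G/\lambda$. Now use $|S|^2\le(1+\frac1\lambda)|S'|^2+(1+\lambda)|S-S'|^2$.
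\end{proof}

Write $e^{2t_i(q,q')}$ for the eigenvalues of $q$ relative to $q'$. We recall that \emph{a symmetric convex function of $t(q,q')$ is jointly convex in $(q,q')$}. Indeed, $\max_it_i$ is convex since the geometric mean of inner products is monotone. Applying this on exterior powers shows that $t$ at a midpoint is majorized by the mean of its ordered values at the endpoints.

For an integer $d\ge1$ and $c\in[0,\infty)^m$, let
$$\varphi_d(c)=200d\sum_i\Big(c_i+\frac{e^{-2c_i}-1}2\Big)+\sum_{l=1}^d\ \max_{|J|\le l}\ \sum_{i\in J}(c_i-1),$$
where $J\subset\{1,\dots,m\}$ may be empty.

\begin{lemma}\label{lem:env}
Let $\Phi$ be admissible, and suppose its gradient has at most $d$ negative eigenvalues at every point. Then
$$\widehat\Phi(q,\sigma)=\min_{q'\ge q}\big(\Phi(q',\sigma)+\kappa\varphi_d(t(q',q))\big)$$
is admissible, and $\widehat\Phi\le\Phi$. Let $q'$ be a minimizer, and evaluate $\widehat\Phi$ at $(q,\sigma)$ and $\Phi$ at $(q',\sigma)$. The two functions have the same gradient $W$ and the same $\sigma$-derivative. Moreover,
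\begin{enumerate}
\item[(i)] $W\ge-201\kappa d$,
\item[(ii)] $Q_{\widehat\Phi}\ge Q_\Phi$ and $|S_q\theta|^2\le(1+\frac1{50d})|S_{q'}\theta|^2+\frac2\kappa(Q_{\widehat\Phi}-Q_\Phi)(\theta)$, and
\item[(iii)] $\tr(W\Ric_q)\ge\tr(W\Ric_{q'})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\varphi_d$ is non-negative, proper, symmetric and convex, and $\varphi_d(0)=0$. So the minimum exists, $\widehat\Phi$ is convex, and $\widehat\Phi\le\Phi$. The lower bound and the equivariance are inherited from $\Phi$.

Put $c=t(q',q)$. For $g\in GL(\fn)$ we have $\widehat\Phi(g^*q,\tilde\sigma)\le\Phi(g^*q',\tilde\sigma)+\kappa\varphi_d(c)$, with equality at $g=1$, $\tilde\sigma=\sigma$. A convex function touched from above by a differentiable one is differentiable there. Hence $\widehat\Phi$ is differentiable, with the asserted derivatives. In particular, $W$ is self-adjoint for both $q$ and $q'$. Choose a $q'$-orthonormal eigenbasis $e_i$ of $W$ with $q(e_i,e_j)=\delta_{ij}/x_i$, where $x_i=e^{2c_i}\ge1$.

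Minimality under diagonal variations of $q'$ says that $W_i=-\kappa v_i$, where
$$v_i=200d\,(1-1/x_i)+r_i-s_i,\qquad s_i\ge0,\quad s_ic_i=0 .$$
Here $r$ is a sum, over $l=1,\dots,d$, of convex combinations of indicator vectors of maximizing sets $J$. Thus $0\le r_i\le d$, with $r_i=0$ if $c_i<1$, and $r_i\ge r_k$ if $c_i>c_k$. This proves (i).

If $c_i>0$ then $W_i<0$, so at most $d$ of the $c_i$ are positive. Suppose $c_i>c_k$. If $c_i>1$, the term $l=\#\{a:c_a\ge c_i\}$ gives $r_i\ge r_k+1$. If $c_i\le1$, then $200(1/x_k-1/x_i)\ge50(c_i-c_k)$. Hence $v_i-v_k\ge\min\{1,50d(c_i-c_k)\}$. Now Lemma \ref{lem:gap}, with $t=-c$ and $w=-v$, is (ii).

For (iii), let $\mu_{ijk}$ be the structure constants of the basis $e_i$, and write $X=x_ix_j/x_k$. In the corresponding $q$-orthonormal basis, the squared structure constants are $X\mu_{ijk}^2$. Inner derivations act trivially on $\gr$, so $Q_\Phi(\ad e_i)=\frac12\sum_{j,k}\mu_{ijk}^2(W_k-W_j)$. By \eqref{eq:ric},
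\begin{align*}
\tr W(\Ric_q-\Ric_{q'})&=\sum_i(x_i-1)\,Q_\Phi(\ad e_i)+\frac\kappa4\sum\mu_{ijk}^2\,T(v),\\
T(v)&=v_k(X-1)+(v_i-v_k)(X-x_j)+(v_j-v_k)(X-x_i).
\end{align*}
It suffices to show that $T(v)\ge0$ for each triple. The expression $T$ is linear in $v$. Since $s_a>0$ forces $x_a=1$,
$$T(-s)=s_k(x_i-1)(x_j-1)+(s_ix_j+s_jx_i)(1-1/x_k)\ge0 .$$
For the vectors $r$ and $1-1/x$, the last two terms of $T$ are non-negative, because $X-x_j$ has the sign of $c_i-c_k$. This settles the case $X\ge1$.

If $X<1$, put $y=1-X$, $A=1-x_i/x_k$ and $B=1-x_j/x_k$. Then $A,B\ge y>0$, so $AB\ge y(A+B-y)\ge y(1-1/x_k)$. Therefore
$$T(1-1/x)=\frac{x_j}{x_i}A^2+\frac{x_i}{x_j}B^2-y(1-1/x_k)\ge y(1-1/x_k).$$
On the other hand, $T(r)\ge-yr_k\ge-2d\,y(1-1/x_k)$. So $T(v)\ge0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:test}]
We first build a function comparing $q$ with $\sigma$. Let $e^{2t_i}$ be the eigenvalues, relative to $\sigma$, of the metric that $q$ induces on $\gr$. Let $a(i)$ be the index of the block containing the $i$-th eigenvector. Put
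$$\Psi(q,\sigma)=\sum_{i<k,\ a(i)=a(k)}\tfrac1{50}\log\big(2\cosh50(t_i-t_k)\big)+\sum_{a(i)>a(k)}(t_i-t_k).$$
This function is smooth and invariant. To see that it is convex, fix a splitting $\fn\cong\gr$ and set $\sigma_s=\bigoplus e^{-2sa}\sigma_a$. As $s\to\infty$, the numbers $t(q,\sigma_s)$ are $t_i+s\,a(i)+o(1)$. So, after subtracting constants, the convex functions $\sum_{i<k}\frac1{50}\log(2\cosh50(t_i-t_k))$ of $t(q,\sigma_s)$ converge to $\Psi$.

The gradient $w$ of $\Psi$ preserves the $q$-orthogonal splitting of the chain. Its eigenvalues are $w_i=\sum_k\eta_{ik}$, where $\eta_{ik}=\tanh50(t_i-t_k)$ within a block and $\eta_{ik}=\operatorname{sign}(a(i)-a(k))$ otherwise. The gradient in $\sigma$ is $-w$. Hence $|w_i|\le m$. The trace of $w$ on each block is constant, so $\gamma=\ip{\beta,w}$ is constant. Also, $w_k-w_j\ge2\eta_{kj}$ whenever $\eta_{kj}>0$. We apply Lemma \ref{lem:gap} to the diagonal blocks of $\theta$. Every other entry contributes $\frac12\theta_{kj}^2$ to $|S_q\theta|^2$ and at least $\theta_{kj}^2$ to $Q_\Psi(\theta)$. Thus
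$$|S_q\theta|^2\le(1+\tfrac1{50})|S_\sigma\theta|^2+2Q_\Psi(\theta).$$

Now start from
$$\Phi_0=\tfrac12\big(\log\vol q+\tfrac18|\mu|_q^2+b\big)+\kappa\Psi,\qquad\text{with gradient }\ \tfrac12(1+\Ric_q+\beta)+\kappa w .$$
Along geodesics, $|\mu|_q^2$ is a positive sum of exponentials. The remaining terms together have positive gradient. So $\Phi_0$ is admissible. Since $|1+\Ric_q|\ge|\beta|$ by \eqref{eq:beta}, the function $\Phi=\Phi_0$ satisfies
\begin{align}
\ip{W,1+\Ric_q}-|W|^2&\ge-\kappa'(\gamma+\kappa n^3),\label{eq:inv1}\\
|S_q\theta|^2&\le\Gamma\big(|S_\sigma\theta|^2+\tfrac2{\kappa'}Q_\Phi(\theta)\big)\label{eq:inv2}
\end{align}
with $\kappa'=\kappa$ and $\Gamma=1+\frac1{50}$.

Let $d$ run down through the powers of two, from the one in $[m,2m)$ to $d=1$. At each stage, replace $\Phi$ by
$$(1-\alpha_d)\widehat\Phi+\alpha_d\,b,\qquad\alpha_d=201\kappa d/\beta_{\lfloor d/2\rfloor+1}.$$
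By Lemma \ref{lem:eigen}, $\alpha_d\le26000\,\eps\,d^{-1/6}$, so $\sum\alpha_d<\frac12$. The new gradient is at least $\alpha_d\beta-201\kappa d$, and so it has at most $\lfloor d/2\rfloor$ negative eigenvalues. Thus Lemma \ref{lem:env} applies at the next stage, and the final function satisfies (i). Its $\sigma$-derivative is bounded.

The left side of \eqref{eq:inv1} is concave in $W$ and non-negative for $W=\beta$, and $Q_b\ge0$. By Lemma \ref{lem:env}, each stage therefore preserves \eqref{eq:inv1} and \eqref{eq:inv2}, with $\kappa'$ multiplied by $1-\alpha_d$ and $\Gamma$ by $1+\frac1{50d}$. At the end, $\kappa'\ge\kappa/2$ and $\Gamma\le e^{0.06}<\frac{17}{16}$. This proves (iii).

Finally, $\Phi\le\frac{\kappa'}\kappa\Phi_0+(1-\frac{\kappa'}\kappa)b$. Along the ray $q(e^{-t\beta}\cdot,e^{-t\beta}\cdot)$ the operator $\beta$ does not change. By \eqref{eq:beta}, the right side has derivative at most $-|\beta|^2-\kappa'\gamma$ along the whole ray. Since $\Phi$ is convex, it follows that $\ip{W,\beta}\ge|\beta|^2+\kappa'\gamma$. Adding this to \eqref{eq:inv1} gives (ii).
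\end{proof}

\section{Almost Einstein metrics with cocompact symmetry}

Throughout this section, $M$ satisfies \eqref{eq:pinch}. Let $H$ be a closed, cocompact group of isometries, with nilradical $N$ and isotropy algebras $\fh_x$. We always replace $H$ by a subgroup of finite index so that $\Ad(H)$ lies in the identity component of $\Aut(\fh)$. Derivations map the radical into $\fn$, so $H$ then acts on the reductive algebra $\fh/\fn$ by inner automorphisms.

\begin{prop}\label{prop:two}
Let $\fn\subset\tilde\ff\subset\fh$, and suppose that $\ff=\tilde\ff/\fn$ is either
\begin{enumerate}
\item[(a)] a line spanned by an element $X$ of the radical such that $\ad X|_\fn$ has imaginary spectrum, or
\item[(b)] an ideal isomorphic to $\mathfrak{sl}_2\R$.
\end{enumerate}
Then $\tilde\ff\cap\fh_x\ne0$ for every $x\in M$.
\end{prop}

By Lemma \ref{lem:compact}, $\fn\cap\fh_x=0$. So the conclusion in case (a) says that $X+\fn$ meets $\fh_x$, which is also trivially true for $X\in\fn$. We deduce the main theorem first and prove the proposition afterwards.

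\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $K=G_x$, with Lie algebra $\fk$, and pass to finite index in $I$ as above. There is a $K$-invariant Levi decomposition $\fg=\fg_1\ltimes\fg_2$, and any two are conjugate under the centralizer of $K$ in $G$ \cite{Mostow2,Taft}. We have a surjection $p:I\to\operatorname{Int}(\fg_1)$. Choose an Iwasawa decomposition $\fg_1=\fk_1+\fa+\fn_1$ with $p(\fk)\subset\fk_1$. Let $\vartheta$ be the Cartan involution and $\fm$ the centralizer of $\fa$ in $\fk_1$. For a root space $\fg_\alpha$, put $\fk_\alpha=(1+\vartheta)\fg_\alpha$.

\smallskip
\textbf{Step 1: $\fm\subset p(\fk)$.} Let $\ft\subset\fm$ be maximal abelian. The subalgebra $\ft+\fa+\fn_1$ defines a closed, cocompact subgroup of $\operatorname{Int}(\fg_1)$. Its preimage $H$ acts cocompactly on $M$ and has solvable Lie algebra $\fh=\ft+\fa+\fn_1+\fg_2$.

The nilradical $\fn$ of $\fh$ contains $\fn_1$, and we claim that $p(\fn)=\fn_1$. Suppose $Y_\ft+Y_\fa+Y_2\in\fn$. The semi-simple element $Y_\ft+Y_\fa$ centralizes $\fn_1$, so $Y_\fa=0$. Then $Y_\ft$ centralizes $\fn_1$ and $\vartheta\fn_1$, which generate $\fg_{nc}$, and so $Y_\ft\in\fg_c$. On each composition factor of the $\fg$-module $\fg_2\otimes\mathbb C$, the element $Y_2$ is a scalar, $Y_\ft$ is traceless and semi-simple, and their sum is nilpotent. Hence $Y_\ft$ centralizes $\fg_2$. It therefore lies in the largest compact semi-simple ideal of $\fg$, which is zero by Lemma \ref{lem:compact}. This proves the claim.

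For $X\in\ft$, Proposition \ref{prop:two}(a) gives $U\in\fn$ with $X+U\in\fk$. Then $p(U)\in\fk_1\cap\fn_1=0$, so $X\in p(\fk)$.

\smallskip
\textbf{Step 2: $p(\fk)=\fk_1$.} Let $\alpha$ be a simple root with $\dim\fg_\alpha=1$. As before, $\fh=\fk_\alpha+\fa+\fn_1+\fg_2$ is the Lie algebra of a closed, cocompact group. Its Levi factor is $\mathfrak{sl}_2\R$. By Proposition \ref{prop:two}(b), $\fk\cap\fh$ is not contained in the radical of $\fh$. Its image under $p$ is thus a non-zero subspace of $\fk_1\cap p(\fh)=\fk_\alpha$. Hence $\fk_\alpha\subset p(\fk)$.

These conclusions hold for every Iwasawa decomposition with the given $\fk_1$. So the largest ideal $\mathfrak i$ of $\fk_1$ inside $p(\fk)$ contains $\fm$ and these $\fk_\alpha$. Suppose now that $\dim\fg_\alpha>1$, and let $X,Y\in\fg_\alpha$ be non-zero and orthogonal. Then $[\vartheta X,Y]\in\fm$, and $[X,[\vartheta X,Y]]\neq0$ by the representation theory of $\mathfrak{sl}_2$. So $\fm$ has no fixed vector in $\fg_\alpha$, and $\fk_\alpha=[\fm,\fk_\alpha]\subset\mathfrak i$. Since $\fm$ and the $\fk_\alpha$ with $\alpha$ simple generate $\fk_1$, we get $\mathfrak i=\fk_1$.

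\smallskip
\textbf{Step 3: proof of (i) and (iii).} Now take $H=I$, so that $\fn$ is the nilradical of $\fg$. Let $C\supset K$ be a maximal compact subgroup of $G$; it is connected. By Step 2, $\mathfrak c=\fk+(\mathfrak c\cap\fg_2)$. For $Y\in\mathfrak c\cap\fg_2$, Proposition \ref{prop:two}(a) gives $U\in\fn$ with $Y+U\in\fk$. Then $U\in\mathfrak c\cap\fn$, which is zero by Lemma \ref{lem:compact}. Hence $K=C$, and $G/K$ is diffeomorphic to a Euclidean space. The solvable algebra $\fa+\fn_1+\fg_2$ is transitive on $G/K$, by Step 2.

By Abels' global slice theorem \cite{Abels}, $M\cong G\times_KB$ for a $K$-invariant submanifold $B$. The isotropy groups at points of $B$ lie in $K$ and are maximal compact in $G$. So $K$ acts trivially on $B$.

\smallskip
\textbf{Step 4: proof of (ii).} We show that $\fk_1\subset\fk$. Given $X\in\fk_1$, choose $Y\in\fg_2$ with $X+Y\in\fk$. Since $\fk$ normalizes $\fg_1$, the element $Y$ centralizes $\fg_1$. So $\ad Y=\ad(X+Y)-\ad X$ is semi-simple with imaginary spectrum. Choose $U\in\fn$ with $Y+U\in\fk$. The solvable ideal $\fk\cap\fg_2$ of $\fk$ centralizes both $\fk$ and $\fg_1$, so $Y+U$ commutes with $Y$. Thus $\ad U$ is both semi-simple and nilpotent, and $U$ is central in $\fg$.

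The central element $U=U(X)$ is determined by the condition $X-U\in\fk$. Hence $X\mapsto U(X)$ is linear and vanishes on $[\fk_1,\fk_1]$. After multiplication by an element of $G$, any $h\in I$ normalizes both $K$ and $\fg_1$. Then $p(h)$ normalizes $\fk_1$, so it acts trivially on $\fk_1/[\fk_1,\fk_1]$. Therefore $\Ad(h)U=U$. So $|U|$ is $I$-invariant and attains a maximum, and Bochner's formula gives $U=0$.
\end{proof}

\subsection{The orbits of the nilradical} We turn to Proposition \ref{prop:two}. Let $q$ and $F$ refer to the ideal $\fn$. In Section \ref{sec:moment}, use a composition series of the $H$-module $\fn$ which refines the filtration. The group $N$ acts trivially on its factors. Extend operators on $\fn$ by zero on the horizontal space, and put
$$E=\Ric+1,\qquad R=\Theta-\beta .$$
If $\fn=0$, then $u$ is constant and the next lemma is trivial.

\begin{lemma}\label{lem:nil}
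We have $\av|R|\le\eps$ and $\av\tr F\le\eps$. Let $\sigma:M\to\cY$ be smooth and equivariant, with $\av|\tau_u\sigma|$ sufficiently small. Then there is a bounded invariant function $\omega\ge0$ with $\av\omega\le7\eps$ such that
$$|S_q\theta_Z|^2\le\tfrac{17}{16}|S_\sigma\theta_Z|^2+\omega(x)$$
whenever $Z\in\fh$ is horizontal and of unit length at $x$.
\end{lemma}

\begin{proof}
We have $|\det\Ad h|=|\det\Ad h|_\fn|$, so $b(q)+u$ is invariant by Theorem \ref{thm:beta}(ii). Also, $\ip{\nabla u,\nabla b(q)}=-\ip{\beta,\Theta}$. Parts (ii) and (iv) of Lemma \ref{lem:av} now give $\av\ip{\beta,\Theta}=\av|\nabla u|^2=\av\ip{\Theta,\Theta+E}$. Equivalently,
\begin{equation}\label{eq:R}
-\av\ip{\beta,R+E}=\av\ip{R,R+E}.
\end{equation}
Let $\Phi$ be admissible and $f=\Phi(q,\sigma)$. Since $Q'=0$ on $\fn$, Lemma \ref{lem:key} reads
\begin{equation}\label{eq:master}
\Delta_uf\ge\ip{W,1+\Ric_q-\beta}+\ip{W,F}-\ip{W,R+E}+Q_\Phi(\theta_Z)+\partial_\sigma\Phi(\tau_u\sigma),
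\end{equation}
and $\av\Delta_uf\le0$ by Lemma \ref{lem:av}(iii).

First take $\Phi=b$ and $Z=0$. From \eqref{eq:beta} and \eqref{eq:R} we get $\av(\ip{\beta,F}+\ip{R,R+E})\le0$. Hence $\av|R|^2\le\eps^2n^{-3}$ and $\beta_1\av\tr F\le\frac14\eps^2n^{-3}$. By Lemma \ref{lem:eigen}, $\av\tr F\le14\eps^2$.

Next take $\Phi$ from Proposition \ref{prop:test}, and let $\omega$ be the least non-negative function for which the asserted inequality holds. It is bounded and measurable, since $|S_q\theta_Z|=|dq(Z)|$ and $|S_\sigma\theta_Z|=|d\sigma(Z)|$. We have $\ip{W,F}\ge0$ and $|W-\beta|^2-\ip{W-\beta,R+E}\ge-\frac14|R+E|^2$. So \eqref{eq:master} and \eqref{eq:R} give
$$\tfrac\kappa5\av\omega\le\kappa^2n^3+\av\big(\tfrac14|R+E|^2-\ip{R,R+E}\big)+\sup|\partial_\sigma\Phi|\,\av|\tau_u\sigma| .$$
The middle integrand is at most $\frac13|E|^2$. The first two terms on the right therefore total at most $\frac43\kappa\eps$, and the claim follows.
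\end{proof}

\begin{lemma}\label{lem:flow}
Let $H$ act isometrically on a simply-connected symmetric space of non-positive curvature. Then smooth equivariant maps $\sigma_0$ from $M$ to this space exist. For each of them there are smooth equivariant maps $\sigma$ with $\av|d\sigma|^2\le\av|d\sigma_0|^2$ and with $\av|\tau_u\sigma|$ arbitrarily small.
\end{lemma}

\begin{proof}
For existence, fix a point $o$ and let $\sigma_0(x)$ minimize $\int\chi(hx)\,d(\cdot,h^{-1}o)^2\,dh$.

The equation $\partial_t\sigma=\tau_u\sigma$ is the harmonic map heat flow on $(M\times\R,\,g+e^{2u}ds^2)$, for maps independent of $s$. This domain is complete with bounded geometry, the target has non-positive curvature, and $\sigma_0$ has bounded derivatives. So there is a unique solution for all time whose energy density is bounded on finite time intervals \cite{ES,LT}. By uniqueness, it is equivariant and independent of $s$. By \eqref{eq:div}, $\frac d{dt}\av|d\sigma|^2=-2\av|\tau_u\sigma|^2$, and the lemma follows.
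\end{proof}

\subsection{Two estimates for $\mathfrak{sl}_2\R$} Assume that we are in case (b), so that $H$ acts on the hyperbolic plane $\HH$ of curvature $-1$. A point $y\in\HH$ gives a Cartan decomposition $\ff=\mathfrak p_y+\R X_y$. It also gives an inner product $\ip{\,,}_y$ with $|X_y|_y=1$, for which the bracket is $J(\cdot\times\cdot)$, where $J=1$ on $\mathfrak p_y$ and $JX_y=-X_y$. Let $c\ge0$ be the trace of $P^2$ on $\gr$, for a unit vector $P\in\mathfrak p_y$.

The action of $\ff$ on $\gr$ integrates to $SL_2\R$. Each $h\in H$ acts on $\gr$ as $g_hh'$, where $g_h\in SL_2\R$ induces $\Ad h$ on $\ff$ and $h'$ commutes with $SL_2\R$. The next proof ends with a barycenter construction in the style of \cite{BCG}.

\begin{lemma}\label{lem:energy}
There is a smooth equivariant map $y:M\to\HH$ with $|dy|^2\le2.2/(1+c)$.
\end{lemma}

\begin{proof}
Fix $P$ as above, and $0\neq\zeta_0\in\ff$ with $[P,\zeta_0]=\zeta_0$. The elements $h\in H$ with $\Ad(h)\zeta_0=\lambda(h)\zeta_0$ for some $\lambda(h)>0$ form a cocompact subgroup $H'$. It normalizes the preimage $N'$ of $\exp\R\zeta_0\subset H/N$. The group $N'$ is closed and nilpotent, and it acts freely. Let $q'$ be its orbit metric and $v'=\vol q'$. For a unit vector $Z$ tangent to $M'=N'\backslash M$, O'Neill's formula \cite[9.36]{Besse} reads
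\begin{equation}\label{eq:oneill}
(\Ric^{M'}-\Hess\log v')(Z,Z)=\Ric(Z,Z)+2|A_Z|^2+|dq'(Z)|^2 .
\end{equation}
By cocompactness, the curvature of $M'$ and $|\nabla\log v'|$ are bounded. The second variation formula then bounds $\int\Ric^{M'}$ from above, uniformly over all minimal geodesics. So $\int|dq'(Z)|^2\le(1+\eps)L+O(1)$ along any minimal geodesic in $M'$ of length $L$ with tangent $Z$.

Refine the chain $\fn'\supset\fn^0\supset\fn^1\supset\cdots$ by filtering each $\gr_a$ by the eigenvalues of $P$. The result is $H'$-invariant, and $P$ acts on each subquotient $V$ by a scalar $j_V$. Here $\sum j_V^2\dim V=1+c$. Put
$$\ell_0=(1+c)^{-1}\sum_Vj_V\log\vol(q'\text{ on }V).$$
The map $h'$ has the same determinant on opposite weight spaces of $\gr_a$. Hence $\ell_0(hx)=\ell_0(x)-\log\lambda(h)$ for $h\in H'$. Moreover, $|d\ell_0(Z)|^2\le|dq'(Z)|^2/(1+c)$. Integrating in $M'$, we find
$$\ell_0(x')-\ell_0(x)\le\Lambda\,d(x,x')+O(1),\qquad\Lambda^2=\frac{1+\eps}{1+c}.$$
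So $x\mapsto\sup_{x'}(\ell_0(x')-\Lambda d(x,x'))$ is finite and $\Lambda$-Lipschitz, and it transforms like $\ell_0$. The heat semigroup at time $t$ increases Lipschitz constants by a factor of at most $e^{(1+\eps)t}$. Applying it briefly, we get a smooth function $\ell$ which transforms like $\ell_0$ and has $|d\ell|^2\le1.1/(1+c)$.

On the half cone $\Ad(H)\zeta_0$, define $\ell(x,\Ad(h)\zeta_0)=\ell(h^{-1}x)$ and $B(y,\zeta)=\log|\zeta|_y$. Both increase by $\log\lambda$ when $\zeta$ is multiplied by $\lambda$. The function $B(\cdot,\zeta)$ is a Busemann function. If $\nu_y$ is the visual measure on the circle of rays, then $e^{B}\nu_y$ does not depend on $y$. Since $\Hess e^{3B}=3e^{3B}(1+2\,dB\otimes dB)$, the $H$-invariant function
$$\int e^{4B(y,\zeta)-4\ell(x,\zeta)}\,d\nu_y(\zeta)$$
is proper and strictly convex in $y$. Its minimizer $y(x)$ is smooth and equivariant.

Let $\nu$ be the probability measure proportional to $e^{4B-4\ell}\nu_y$ at $(x,y(x))$. Choose an orthonormal basis at $y(x)$ in which the components $\xi_1,\xi_2$ of $dB$ are orthogonal in $L^2(\nu)$, and put $h_i=\int\xi_i^2d\nu$. Differentiating the critical point equation gives $(1+2h_i)\,dy^i=4\int\xi_i\,d_x\ell\,d\nu$. By Bessel's inequality,
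$$|dy|^2\le\max_i\frac{16h_i}{(1+2h_i)^2}\int|d_x\ell|^2d\nu\le\frac{2.2}{1+c}.\qedhere$$
\end{proof}

For $\bar q\in\cP(\ff)$ and $y\in\HH$, regard $\bar q$ as an operator by means of $\ip{\,,}_y$. Put $t=\tr\bar q$, and let $e$ be the trace of $\bar q^{-1}$ over $\mathfrak p_y$. The map $y\mapsto\ip{\,,}_y$ is totally geodesic, so
$$\bar\Phi(\bar q,y)=\log\vol\bar q+\log t$$
is smooth, convex and invariant. Its gradient is $W=1+2\bar q/t$, and its $y$-derivative is bounded.

\begin{lemma}\label{lem:sl2}
We have $4/t\le e$ and $\tr(W\Ric_{\bar q})\ge-\frac{17}8e$. Moreover, $\sum_aQ'(Z_a)\ge0$ for any $\bar q$-orthonormal basis $Z_a$.
\end{lemma}

\begin{proof}
Write $X=X_y$, $\rho=\bar q(X,X)$ and $D=\det\bar q$. Let $a$ and $\delta$ be the trace and determinant of $\bar q|_{\mathfrak p_y}$. Then
$$t=a+\rho,\qquad D=z\rho\delta\ \text{ with }0<z\le1,\qquad\delta\le a^2/4,\qquad e\ge a/\delta\ge4/t .$$
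Let $l_i$ be the eigenvalues of $J\bar q$, and let $T=\sum l_i=a-\rho$. By \cite{Milnor}, the corresponding Ricci eigenvalues are $(l_i^2-(l_j-l_k)^2)/2D$. As $l_1l_2l_3=-D$, this says that
$$\Ric_{\bar q}=\frac TD\,J\bar q-\frac{T^2}{2D}-2(J\bar q)^{-1}.$$
We have $\tr(J\bar q)^{-1}=e-\delta/D$ and $\tr(J\bar q^2)=tT-2\delta$. Therefore
\begin{align*}
2tD\big(\tr(W\Ric_{\bar q})+\tfrac{17}8e\big)&=tT^2+4\delta(3\rho-a)-8D+\tfrac14tDe\\
&\ge tT^2+4\delta(3\rho-a)+z\rho\big(\tfrac14at-8\delta\big).
\end{align*}
Scale so that $a=1$. The last expression is affine in each of $z\in[0,1]$ and $\delta\in[0,\frac14]$. It is clearly non-negative for $\delta=0$. For $\delta=\frac14$, it equals $\rho(\rho^2-\rho+2)$ at $z=0$ and $\rho(\rho^2-\frac34\rho+\frac14)$ at $z=1$. Both are positive.

For the last claim, note that $T$ does not depend on $y$. So the derivative of $t=T+2\rho$ in a direction $P\in\mathfrak p_y$ is $4\bar q(X,[P,X])$. For $Z=P+sX$, the Killing field on $\HH$ has $\nabla_ZZ=s[X,P]$ at $y$. Hence $Q'(Z)=-\frac4t\,s\,\bar q(X,Z-sX)$. Summing over the $Z_a$ gives $\frac4t(\rho\delta/D-1)\ge0$.
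\end{proof}

\subsection{Proof of Proposition \ref{prop:two}} We begin by choosing $\sigma$.

In case (a), $X$ commutes with $H$ on each irreducible module $\gr_a$, so it is semi-simple there. The inner products for which it is skew-symmetric form a non-empty, invariant, totally geodesic submanifold of $\cY$. Lemma \ref{lem:flow} gives a map $\sigma$ into this submanifold with $\av|\tau_u\sigma|$ as small as we wish. Then $S_\sigma\theta_Z=0$ for $Z\in\tilde\ff$.

In case (b), fix $o\in\HH$. Let $\cY_0\subset\cY$ consist of the inner products for which $X_o$ is skew-symmetric and $\mathfrak p_o$ is symmetric. It is non-empty \cite{Mostow1}. Any two of its points differ by a positive operator commuting with $SL_2\R$. Hence $\cY_0$ is totally geodesic, and the map $\HH\times\cY_0\to\cY$, $(g\cdot o,\sigma')\mapsto g\cdot\sigma'$, sends geodesics to geodesics. This map is equivariant when $h$ acts on $\cY_0$ by $h'$. Apply Lemma \ref{lem:flow} to each factor, starting on $\HH$ from the map of Lemma \ref{lem:energy}. We obtain $y:M\to\HH$ and $\sigma:M\to\cY$, with $\av|\tau_uy|$ and $\av|\tau_u\sigma|$ as small as we wish, such that
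$$(1+c)\av|dy|^2\le2.2,\qquad|S_\sigma\theta_Z|^2=c\,|dy(Z)|^2\quad\text{for }Z\in\tilde\ff .$$

Suppose now that $\tilde\ff\cap\fh_x=0$ at some point. Since $\tilde\ff$ is an ideal, the principal orbit theorem shows that this holds on an open set $\Omega$ of full measure. The algebra $\ff$ acts on $N\backslash M$. Its orbit metric $\bar q$ is smooth everywhere, and we take $\Omega$ to be exactly the set where it is positive definite. On $\Omega$, let $f=\log\vol\bar q$ in case (a) and $f=\bar\Phi(\bar q,y)$ in case (b).

Apply Lemma \ref{lem:key} on $N\backslash\Omega$ with $\varrho=u+\log\vol q$, and use \eqref{eq:oneill} with $N$ in place of $N'$. If $Z\in\tilde\ff$ is horizontal and of unit length, then $|A_Z|^2\le\tr F$ and $\Hess u(Z,Z)=-R(Z,Z)$. Also, $W>0$ and $\tr W\le5$. With Lemmas \ref{lem:nil} and \ref{lem:sl2}, we get
$$\Delta_uf\ge\tr W+\tr(W\Ric_{\bar q})-\tfrac{17}{16}\sum_aW_a|S_\sigma\theta_{Z_a}|^2-\eta .$$
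Here $Z_a$ is a $\bar q$-orthonormal eigenbasis of $W$. The error is $\eta=5(|E|+|R|+2\tr F+\omega)$, plus a fixed multiple of $|\tau_uy|$ in case (b). So we may assume that $\av\eta<10^{-3}$.

In case (a), this says that $\Delta_uf\ge\psi:=1-\eta$. In case (b), we have $e=\sum|dy(Z_a)|^2\le|dy|^2$ and $\sum W_a|dy(Z_a)|^2=e+4/t\le2e$. By Lemma \ref{lem:sl2},
$$\Delta_uf\ge\psi:=5-\tfrac{17}8(1+c)|dy|^2-\eta .$$
In both cases $\psi$ is bounded and $\av\psi>0.3$.

The function $e^{2f}$ extends by zero to a smooth invariant function on $M$. For $s>0$, put $f_s=\frac12\log(e^{2f}+s)$. Then
$$\Delta_uf_s\ge\frac{e^{2f}}{e^{2f}+s}\,\psi$$
on all of $M$. This holds on $\Omega$ because $f_s$ is a convex increasing function of $f$, and off $\Omega$ because $f_s$ is minimal there. Averaging and letting $s\to0$ gives $\av\psi\le0$, a contradiction. This proves Proposition \ref{prop:two}, and with it Theorem \ref{thm:main}.\qed

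\section{Sharpness of the pinching}

We prove Theorem \ref{thm:sharp}. Following Will \cite{Will}, we let an extension of $SU(2)\times\R$ degenerate to a solvable group.

Let $k=\lfloor(n-4)/6\rfloor\ge2$. Let $e$, $f=e^*$ and $h=[e,f]$ be the standard generators in the irreducible representation of $\mathfrak{sl}_2$ on $\mathbb C^k$. Thus $h$ has eigenvalues $k-1,k-3,\dots,1-k$, and $\tr_{\mathbb C}h^2=k(k^2-1)/3$. Take a basis of $\mathfrak{su}(2)$ with $[X_a,X_{a+1}]=2X_{a+2}$, indices modulo $3$. Put
$$V=V_1\oplus V_2\oplus V_3\oplus\R^{n-4-6k},\qquad V_a=\mathbb C^k,$$
with its standard inner product. For $s>0$, let $X_a$, $X_{a+1}$, $X_{a+2}$ act on $V_a$ by
$$ih,\qquad s^{-1}e-sf,\qquad i(s^{-1}e+sf),$$
and trivially on the last summand. Let a generator $Z$ of $\R$ act on $V$ by the scalar $(\dim V)^{-1/2}$.

The group $G=(SU(2)\times\R)\ltimes V$ is simply-connected and has dimension $n$. Give it the left-invariant metric for which $Z,\lambda sX_1,\lambda sX_2,\lambda sX_3$ are orthonormal and orthogonal to $V$, where $\lambda^2=3/(k(k^2-1))$.

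As $s\to0$, the structure constants in this frame converge. In the limit the four vectors commute, and $\lambda sX_a$, $\lambda sX_{a+1}$, $\lambda sX_{a+2}$ act on $V_a$ by $0$, $\lambda e$, $i\lambda e$. For an orthogonal semi-direct product of abelian algebras, with orthonormal generators acting by $\theta_i$ with symmetric parts $S_i$, the Ricci operator is block diagonal. By \cite[7.38]{Besse}, its two blocks are
$$(-\tr S_iS_j)_{ij}\qquad\text{and}\qquad\sum_i\big(\tfrac12[\theta_i,\theta_i^t]-(\tr\theta_i)S_i\big).$$
By the choice of $\lambda$, the first block is $-1$. The second is $-1+\lambda^2h$ on each $V_a$, and $-1$ on the last summand. So, in the limit,
$$|\Ric+1|^2=\frac{18}{k(k^2-1)},\qquad\|\Ric+1\|_{\mathrm{op}}=\frac3{k(k+1)} .$$
The Ricci operator depends continuously on the structure constants, and $k\ge n/11$. Taking $s$ small proves Theorem \ref{thm:sharp}. In these examples $G_c=SU(2)$ acts freely, and $M$ is diffeomorphic to $S^3\times\R^{n-3}$.\qed

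\end{document}
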